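# Bad primes and Murphy's law for the characteristic numbers of plane curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Count, with multiplicity, the plane curves of degree $d$ and given genus that are tangent to $b$ general lines and pass through the complementary number of general points. We show that this number is smaller in characteristic $p>2$ than in characteristic zero whenever $b\ge 400\,d\log_2p$. We also show that every variety over $\overline{\mathbf Q}$ is stably birational to one of the degenerations of smooth plane curves that enter Zeuthen's method, and that the characteristic numbers of complex del Pezzo surfaces are not deformation invariants.

## Introduction

The *characteristic numbers* of an $s$-parameter family of plane curves count the members that are tangent to $b$ general lines and pass through $s-b$ general points. For smooth conics, for example, they are $1,2,4,4,2,1$, over any algebraically closed field of characteristic other than 2.

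Fulton, Kleiman, and MacPherson [5] reduce problems of ordinary contact to these numbers. Colley and Kennedy [3] extend the reduction to simultaneous contacts of higher order. Both formulas take characteristic numbers as input, and for the family of all curves of a given degree and genus the input is largely unknown. To vindicate and continue the classical computations is described in [5, p. 193] as "possibly the most important part of Hilbert's fifteenth problem remaining open."

Two methods have been used. The first, due to Zeuthen [15], lists the *degenerations*: the codimension-one families of limits of a curve together with its dual. His numbers for smooth cubics were verified by Aluffi [1] and by Kleiman and Speiser [10], and those for quartics by Vakil [13]. Kretschmer [11] treats both degrees by weighted blow-ups, in characteristic zero or greater than the degree, and announces the numbers for quintics. For smooth curves of arbitrary degree $d$, Aluffi [2] reaches $b=2d$. The second method derives the numbers from Gromov–Witten invariants. Graber, Kock, and Pandharipande [7] carry it out in genus at most 2.

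These cases suggest that the numbers are the same in every characteristic greater than $d$, that the degenerations admit a combinatorial list, and that the counts are invariant under deformation. In the present paper we show that all three expectations are false.

- If $p$ is an odd prime and $b\ge 400\,d\log_2p$, then in every genus the characteristic number is strictly smaller in characteristic $p$ than in characteristic zero (Theorem 3). The solutions are counted with multiplicity, so inseparability is not the cause. Thus *every odd prime up to $2^{d/800}$* is bad for smooth curves of degree $d$. For a fixed odd $p$, the proportion of characteristic numbers of degree $d$ that change tends to 1.
- Every irreducible variety over $\overline{\mathbf Q}$ is stably birational to a degeneration of smooth plane curves of each sufficiently large degree (Theorem 4). In large degree, therefore, no smooth variety of complete curves has cohomology spanned by algebraic cycles.
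- Every quartic del Pezzo surface defined over $\overline{\mathbf Q}$ has a characteristic number smaller than that of the general quartic del Pezzo surface (Theorem 5).

The principal tool is Theorem 1, which turns an equisingular family of curves into a degeneration. We pass a smooth curve $G$ through double points of a curve $H$ and study the limits of dual curves at $2G+H$. Each condition imposed on the pair $(G,H)$ is repaid by exactly one more free branch point on $G$. The theorem holds over the integers. Hence a family that exists only in characteristic $p$ gives a degeneration that exists only in characteristic $p$, and solutions are lost in it.

Limits of dual curves along a given family with a double component were computed in characteristic zero by Zeuthen, van Gastel [6], Katz [9], and Esteves, Medeiros, and Sousa [4]. Our Lemma D is a version of their formulas. What is new in Theorem 1 is the existence of families with all the required limits. The encoding of equations by points and lines is due to von Staudt and Mnëv [12]. The idea of transporting it to other moduli problems, and the name "Murphy's law," are taken from Vakil [14].

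In §1 we fix definitions, and in §2 we prove Theorem 1. In §3 we construct the equisingular families. Sections 4 and 5 deduce the first two results. The last section contains an example and the result on del Pezzo surfaces.

Throughout, 2 is invertible. Except in §6(c), the base scheme is $S=\operatorname{Spec}\mathbf Z[1/2]$, and dimensions of $S$-schemes are absolute unless called relative.

## 1. Complete curves

Put $N(d)=d(d+3)/2$. Let $V\subset\mathbf P^{N(d)}_S$ be the Severi scheme of geometrically integral curves of degree $d\geq 2$ with $\delta$ nodes and no other singularities. The nodes impose independent conditions on curves of degree $d$, so $V$ is smooth over $S$, of relative dimension $s=N(d)-\delta$.

For a form $F$ of degree $d$, let $\Delta_F$ be the discriminant of its restriction to a variable line. This is a form of degree $d(d-1)$ on the dual plane, and it vanishes identically just when $F$ is nonreduced. We use the same symbol for its divisor. For a point $P$ of the plane, let $P^*$ be the corresponding line of the dual plane, and extend this notation linearly to zero-cycles. The dual of a curve $F\in V$ with nodes $P_1,\dots,P_\delta$ is
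$$\check F=\Delta_F-2\textstyle\sum P_i^*.$$
Let $\Gamma$ be the closure of the graph of $F\mapsto\check F$ in a product of two projective spaces over $S$. Its geometric points are *complete curves*. Let $\mu$ and $\nu$ be the two hyperplane classes.

Let $\kappa$ be an algebraically closed field of characteristic $p\ge0$, and let $\Gamma^\kappa$ be the closure of the graph of $V_\kappa$. The *characteristic numbers* are
$$\chi_p(d,\delta,b)=\int_{\Gamma^\kappa}\mu^{s-b}\nu^b,\qquad 0\le b\le s.$$
No complete curve passes through every point or is tangent to every line. So $s$ general conditions miss the boundary of the graph. Hence $\chi_p(d,\delta,b)$ counts, with multiplicity, the members of $V_\kappa$ through $s-b$ general points and tangent to $b$ general lines.

In characteristic zero $\Gamma^\kappa$ is the whole fiber of $\Gamma$. In characteristic $p$ it is a union of components of the fiber. Since $\Gamma$ is flat over $S$,
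$$\chi_0(d,\delta,b)=\chi_p(d,\delta,b)+\sum_{\mathcal D}m_{\mathcal D}\int_{\mathcal D}\mu^{s-b}\nu^b.\tag{1}$$
Here $\mathcal D$ runs over the remaining components of the fiber at $p$, and $m_{\mathcal D}>0$. Each term of the sum is nonnegative.

A *degeneration* is a prime divisor of $\Gamma$, or of $\Gamma_{\mathbf C}$, that lies over the locus of nonreduced curves. Since $\mu+\nu$ is ample, a degeneration of $\Gamma_{\mathbf C}$ is always enumeratively relevant in the sense of [13]. A degeneration of $\Gamma$ that lies over the prime $p$ is one of the components $\mathcal D$ in (1).

## 2. Curves with a double component

Write $d=2k+e$ with $k\ge1$. Let $B=\mathbf P^{N(k)}_S\times_S\mathbf P^{N(e)}_S$ be the space of pairs $(G,H)$ of curves of degrees $k$ and $e$, with equations $g$ and $h$. We call a pair over an algebraically closed field *admissible* if

- $G$ is smooth and $H$ is reduced;
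- the intersection number of $G$ and $H$ at each point is at most 2;
- the singular points of $H$ outside $G$ are nodes.

We call these nodes *free*. At a point $P\in G\cap H$ there are formal coordinates in which $G$ is $y=0$ and $H$ is
$$x=0\qquad\text{or}\qquad x^2+y^{n_P}=0\quad(n_P\ge1).\tag{2}$$
In the first case put $n_P=0$. Thus $n_P=1$ at a tangency of $G$ with $H$, and $n_P=2o$ where $G$ crosses two smooth branches of $H$ having contact of order $o$.

Let $B_{n,\delta}\subset B$ be the set of admissible pairs with $\sum n_P=n$ and with $\delta$ free nodes. A *component* of $B_{n,\delta}$ is the closure in $B$ of a point of $B_{n,\delta}$ that is not a specialization of any other. Its *expected codimension* is $n+\delta$.

To an admissible pair we attach a divisor and a line bundle on $G$:
$$E=G\cdot H+\sum n_PP,\qquad \mathcal L=\mathcal O_G(d)(E).$$
The bundle $\mathcal L$ is very ample, of degree $kd+ke+n$.

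**Theorem 1.** *Let $Z$ be a component of $B_{n,\delta}$ of the expected codimension. Let $(G,H)$ be its geometric generic pair, with free nodes $P_1,\dots,P_\delta$. For $D\in|\mathcal L|$ put*
$$\check F_D=\Delta_h+2\Delta_g+\Big(3\,G\cdot H-E+D-2\sum P_i\Big)^*.\tag{3}$$
*Then each $(g^2h,\check F_D)$ is a point of $\Gamma$, and the closure $\mathcal D_Z$ of these points is a degeneration.*

To prove the theorem, we first describe the deformations of a pair within $B_{n,\delta}$ (Lemma A) and all deformations of the curve $g^2h$ (Lemma B). Lemmas C and D read off the limit of the dual curves from the local equations. Lemma E shows that the coefficients in these equations can be prescribed independently.

**Lemma A.** *Let $R$ be a complete discrete valuation ring with algebraically closed residue field. Consider a pair over $R$ whose special fiber is in $B_{n,\delta}$. Its generic fiber is in $B_{n,\delta}$ if and only if the equations (2), and the equation $xy=0$ at each free node, hold over $R$ in suitable coordinates.*

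*Proof.* Transverse intersections persist. At a point with $n_P\ge1$, Weierstrass preparation gives equations $y=0$ and $x^2+c(y)=0$, with $c\in R[[y]]$. The generic intersection points that specialize to $P$ contribute $\operatorname{ord}_yc\le n_P$ to $n$. Equality holds just when $c$ is $y^{n_P}$ times a unit, and the unit can be absorbed by rescaling $x$.

If equality holds at every $P$, then free nodes can specialize only to free nodes. At such a point the equation is $xy+\theta=0$ with $\theta\in R$, and the node persists just when $\theta=0$. ∎

Let $\zeta$ be the generic point of $Z$, and let $\kappa$ be an algebraic closure of its residue field. Let $\mathcal O$ be the local ring of $\mathbf P^{N(d)}_S$ at the image of $\zeta$ under the finite map $(g,h)\mapsto g^2h$. By [8, $0_{\rm III}$.10.3.1] there is a complete Noetherian local ring $A$, flat over $\mathcal O$, with maximal ideal $\mathfrak m=\mathfrak m_{\mathcal O}A$ and residue field $\kappa$. Let $F$ be the universal form over $A$, scaled so that it reduces to $g^2h$.

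Put $r=h^0(\mathcal O_G(d))=N(d)-N(k+e)$. Since $N(k+e)=N(k)+N(e)+ke$ and $Z$ has the expected codimension,
$$\dim A=r+ke+n+\delta.\tag{4}$$

At each $\kappa$-point of $G$, and at each free node, choose formal coordinates and a trivialization of $\mathcal O(d)$ in which $g^2h$ is $y^2$, $xy^2$, $y^2(x^2+y^{n_P})$, or $xy$.

**Lemma B.** *These coordinates and trivializations lift to $A$ so that $F$ takes the following forms:*

(a) $y^2+\beta_P(x)$, *if $P\in G\setminus H$;*

(b) $xy^2+2\rho y+\beta_P(x)$, *if $n_P=0$;*

(c) $(xy+\rho)^2+\varphi(y)+\beta_P(x)$, *if $n_P\ge1$, where* $\varphi(y)=c_1y+\dots+c_{n_P+1}y^{n_P+1}+y^{n_P+2}$;

(d) $xy+\theta$, *at a free node.*

*Here $\rho,c_j,\theta\in\mathfrak m$ depend on the point, and $\beta_P\in\mathfrak mA[[x]]$.*

*Proof.* Let $F_0$ be the reduction of $F$. The quotient of $\kappa[[x,y]]$ by $(F_0,\partial_xF_0,\partial_yF_0)$ is spanned by $\kappa[[x]]$ in case (a), by $\kappa[[x]]$ and $y$ in case (b), and by $1$ in case (d).

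In case (c) the ideal contains $xy^2$, $y^{n_P+2}$, and $2x^2y+(n_P+2)y^{n_P+1}$. So the quotient is spanned by $\kappa[[x]]$, $xy$, and $y,\dots,y^{n_P+1}$.

All other terms can therefore be removed modulo $\mathfrak m^2,\mathfrak m^3,\dots$ in succession, by changing coordinates and multiplying by units. The process converges because $A$ is complete. ∎

In cases (a), (b), (c) define the *polar term* $\pi_P(x)$ to be, respectively,
$$0,\qquad-\rho^2/x,\qquad\varphi(-\rho/x).$$
Fix a point $Q\in G\setminus H$, and choose $r$ Taylor coefficients at $Q$ that form coordinates on $H^0(\mathcal O_G(d))$. Let $a_1,\dots,a_r$ be the corresponding coefficients of $\beta_Q$. We call the elements $\rho$, $c_j$, $\theta$, $a_i$ the *parameters*. By (4), their number is $\dim A$.

An *arc* is a local homomorphism from $A$ to a complete discrete valuation ring $R$ that induces the identity on the residue field $\kappa$. Given an arc, let $t$ be a uniformizer, and regard $F$ as a form over $R$.

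Choose affine coordinates and a partial derivative $\partial$ such that $\partial g$ does not vanish identically on $G$. In the local ring of $\mathbf P^2_R$ at the generic point of $G$, the elements $t$ and $\partial F$ generate the maximal ideal. So the quotient $R'$ of this ring by $\partial F$ is a discrete valuation ring, with uniformizer $t$ and residue field $\kappa(G)$. If a nonzero $\sigma\in tR$ divides $F$ in $R'$, we write $[F/\sigma]$ for the residue of the quotient. It is a rational section of $\mathcal O_G(d)$.

**Lemma C.** *Let $0\ne\sigma\in tR$. Suppose that $\sigma$ divides each $a_i$ and each $\pi_P$, and that $\sigma t$ divides $\varphi'(-\rho/x)^2$ at each point of type (c). Then $\sigma$ divides every $\beta_P$, and it divides $F$ in $R'$. The Laurent expansion of $[F/\sigma]$ at $P$ is the reduction of $(\pi_P+\beta_P)/\sigma$.*

*Proof.* We work at $P$, in the localization of $R[[x,y]]$ at the prime $(t,y)$. There $x$ is a unit, and $\partial$ extends to this ring. Completing the square gives
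$$F=\varepsilon z^2+\pi_P+\beta_P+\eta,\tag{5}$$
where $\varepsilon$ is a unit, $z\equiv y$ modulo $t$, and $\sigma t$ divides $\eta$. In cases (a) and (b) this is clear, with $\eta=0$. In case (c) put $z_0=y+\rho/x$ and expand $\varphi$ about $-\rho/x$. We obtain
$$F=\varepsilon z_0^2+\varphi'(-\rho/x)z_0+\pi_P+\beta_P,\qquad\varepsilon\equiv x^2\pmod{(t,y)}.$$
So (5) holds with $\eta=-\varphi'(-\rho/x)^2/4\varepsilon$.

Suppose that $\sigma'\in tR$ divides both $\sigma$ and $\beta_P$. By (5), $\partial F$ is a unit times $z$ plus a multiple of $\sigma'$. This remains true if $F$ is first multiplied by a unit, so the choice of trivialization does not matter. Modulo $\partial F$, therefore, $\sigma't$ divides $z^2$. It follows that $\sigma'$ divides $F$ in $R'$, and that the expansion of $[F/\sigma']$ at $P$ is the reduction of $(\pi_P+\beta_P)/\sigma'$.

Now let $\sigma'$ be a greatest common divisor of $\sigma$ and the coefficients of all the $\beta_P$. If it were a proper divisor of $\sigma$, then $[F/\sigma']$ would be a nonzero regular section of $\mathcal O_G(d)$. Its $r$ chosen Taylor coefficients at $Q$ would vanish, which is impossible. ∎

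**Lemma D.** *Under the hypotheses of Lemma C, suppose that $u=[F/\sigma]$ is nonzero. Then $\Delta_F/\sigma^k$ has coefficients in $R$. Its reduction is nonzero, with divisor*
$$\Delta_h+2\Delta_g+(3\,G\cdot H+\operatorname{div}u)^*.$$

*Proof.* Choose general affine coordinates $X,Y$, and scale $g$, $h$, $F$ to be monic in $Y$. Restrict to a line $X=\text{const}$ whose reduction is transverse to $G\cup H$. Let $Y_1,\dots,Y_k$ be the roots of $g$ on this line.

By Hensel's lemma $F=F_0F_1\cdots F_k$, where $F_0$ reduces to $h$ and $F_i$ reduces to $(Y-Y_i)^2$. In the form (a) of Lemma B, $y^2$ reduces to $g^2h$. Hence
$$\operatorname{disc}F_i\equiv-4\sigma\,\frac{u}{h\,g_Y^2}(Y_i)\pmod{\sigma t}.$$
By the product formula for discriminants, $\Delta_F/\sigma^k$ reduces on this line to a nonzero constant times
$$\Delta_h\prod_i\frac{u}{h\,g_Y^2}(Y_i)\;\prod_ih(Y_i)^4\prod_{i<j}(Y_i-Y_j)^8=\Delta_h\,\Delta_g^2\prod_i(h^3u)(Y_i).$$
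The last product is the norm of $h^3u$ under the projection of $G$ to the $X$-axis. This proves the formula after restriction to a general line of the dual plane, and the lemma follows. ∎

**Lemma E.** *The parameters generate an $\mathfrak m$-primary ideal of $A$.*

*Proof.* Otherwise they lie in a prime $\mathfrak p$ with $\dim A/\mathfrak p=1$. The normalization of $A/\mathfrak p$ gives an arc that kills the parameters but not $\mathfrak m$.

Lemma C applies to this arc with every $\sigma$, so all the $\beta_P$ vanish. By form (a), the generic curve $F$ has infinitely many singular points, and so it is geometrically nonreduced. After a finite extension of $R$ we can write $F=\tilde g^2\tilde h$ with $\tilde g$ nonconstant. The only repeated factor of $g^2h$ is $g$, so we may assume that $\tilde g$ and $\tilde h$ reduce to $g$ and $h$.

In cases (b), (c), (d), the equation $F$ is now exactly $xy^2$, $y^2(x^2+y^{n_P})$, or $xy$. By unique factorization in $R[[x,y]]$ and Lemma A, the generic pair $(\tilde g,\tilde h)$ lies in $B_{n,\delta}$. It specializes to $\zeta$, and $Z$ is a component, so it maps to $\zeta$ itself. Then the arc kills $\mathfrak m_{\mathcal O}$, and hence $\mathfrak m$. This is a contradiction. ∎

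*Proof of Theorem 1.* Since $\Gamma$ is closed, we may assume that $D$ is reduced and disjoint from $H$. Let $u$ be a rational section of $\mathcal O_G(d)$ with divisor $D-E$. It has a simple pole at each point of type (b), and a pole of order exactly $n_P+2$ at each point of type (c).

Let $M$ be a positive common multiple of the numbers $n_P+2$. In $A[[\tau]]$ impose one equation for each parameter:
$$\rho=\rho^0\tau^{M/(n_P+2)},\qquad c_j=c_j^0\tau^{M-jM/(n_P+2)},\qquad\theta=0,\qquad a_i=a_i^0\tau^M.$$
These make each $\pi_P$ divisible by $\tau^M$. Choose the constants $\rho^0,c_j^0\in A$ so that $\pi_P/\tau^M$ reduces to the polar part of $u$ at $P$. This is possible: the leading coefficient determines a nonzero residue for $\rho^0$, and the other coefficients then determine the residues of the $c_j^0$. Choose the $a_i^0$ to reduce to the chosen Taylor coefficients of $u$ at $Q$.

There are $\dim A$ equations, so the quotient ring has dimension at least 1. By Lemma E it becomes Artinian when we set $\tau=0$. Normalizing a one-dimensional component therefore gives an arc $A\to R$ on which the equations hold, with $0\ne\tau\in tR$.

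Put $\sigma=\tau^M$. At a point of type (c), $\varphi'(-\rho/x)$ is divisible by $\tau^{M(n_P+1)/(n_P+2)}$, so its square is divisible by $\sigma t$. Lemma C applies. It shows that $[F/\sigma]-u$ is regular and that its chosen Taylor coefficients vanish. Thus $[F/\sigma]=u$.

Next we check that the generic curve $F$ belongs to $V$. It has $\delta$ nodes, since each $\theta$ is zero. Any other singular point would specialize to a point $P\in G$. Its local coordinates $x,y$ would have positive valuation $v$ in a finite extension of $R$. We exclude this in each case.

- In case (a), $x$ would be a multiple root of $\beta_P/\sigma$. But the reduction $u$ of this series has at most a simple zero.
- In case (b), the equations $F=\partial_yF=0$ give $\rho^2=x\beta_P(x)$. But $v(\rho^2)=v(\sigma)<v(x\beta_P(x))$.
- In case (c), scale $v$ so that $v(\rho)=1$ and $v(\sigma)=n_P+2$. If $v(y)\ge1$, then $(xy+\rho)^2$ has valuation 2, and the other terms of $F$ have valuation at least $n_P+2$. If $v(y)<1$, then $v(\varphi(y))=(n_P+2)v(y)<v(\sigma)$, while $\partial_xF=0$ gives $v(xy+\rho)>n_P+1$. In either event $F\ne0$.

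Suppose that $F=F_1F_2$ over a finite extension of $R$, with both factors nonconstant. If $g$ divided both reductions, then $y^2+\beta_P$ would factor at a point $P$ of $D$. Then $-\beta_P$ would be a square, although $u$ has a simple zero there. So the reductions have no common component. One of them contains $G$, so they meet at a point of $G$. This point is the limit of a generic intersection point of $F_1$ and $F_2$, which we have just excluded. Hence the generic curve is in $V$.

By Lemma D, its dual curve specializes to $\check F_D$. So $(g^2h,\check F_D)$ lies in $\Gamma$.

Finally, this complete curve determines $G$, $H$, and $D$. Since $H^1(\mathcal O_G(d))=0$, we have $\dim|\mathcal L|=r+ke+n-1$. By (4),
$$\dim\mathcal D_Z=\dim Z+\dim|\mathcal L|=\dim\mathbf P^{N(d)}_S-\delta-1=\dim\Gamma-1.\qquad∎$$

## 3. Arrangements of lines and conics

Let $f$ be either an odd prime $p$ or a nonconstant irreducible element of $\mathbf Z[t_1,\dots,t_m]$. In the first case put $m=0$. Let $K$ be the fraction field of $\mathbf Z[t_1,\dots,t_m]/(f)$. We assume that $0,1,t_1,\dots,t_m$ are distinct in $K$.

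**Theorem 2.** *There is an integer $e_0\ge24$, depending only on $f$, with the following property. Put $k=4e_0+3$, and suppose that*
$$e\ge4e_0+2,\qquad0\le\delta\le\binom e2-\binom{4e_0+2}2.$$
*Then, for some $n\le2e_0e$, there is a component $Z$ of $B_{n,\delta}$ of the expected codimension such that:*

(i) *Each component of the generic curve $H$ is either a line containing at least two transverse intersections of $G$ and $H$, or a smooth curve with a point that is not a flex.*

(ii) *If $f=p$, then $Z$ lies over $p$, and $e_0\le34\log_2p+7$.*

(iii) *If $f$ is nonconstant and $\delta=0$, then the function field of $Z$ is purely transcendental over $K$.*

In Lemma F we encode $f$ by points and lines, taking care to get the expected codimension. In Lemma G we convert incidences into tangencies, so that only double points appear. Lemma H supplies the remaining curves.

**Lemma F.** *There is a finite list $I$ of incidences between labeled points and lines, and a component $Y$ of its space of realizations over $S$, with these properties. The codimension of $Y$ in the product of planes and dual planes is $|I|$. Its function field is purely transcendental over $K$. Its generic member has distinct points, distinct lines, and no incidences outside $I$.*

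*There are $5\gamma+m+2$ points and $6\gamma+1$ lines for some $\gamma\ge1$. If $f=p$, then $\gamma\le2\log_2p$.*

*Proof.* Form a sequence of polynomials that begins with $0,1,t_1,\dots,t_m$, in which each later term is the sum or product of two earlier terms, and in which some two terms differ by $f$. For $f=p$, reach $p$ by doubling and adding 1; this takes at most $2\log_2p$ steps.

Delete repeated terms, and stop at the first term $v$ that is congruent modulo $f$ to an earlier term $v'$. Let $\gamma$ be the number of steps. The terms before $v$ are distinct in $K$, and $v-v'$ is a nonzero multiple of $f$. No step adds 0 or multiplies by 0 or 1.

Take a line $L$ and regard it as the line at infinity. Mark on it the slope $\infty$ and the slopes given by the terms before $v$. These are $m+\gamma+2$ distinct points.

Consider a quadrangle with vertices $1,2,3,4$ outside $L$, no three collinear, and let $s_{ij}$ be the slopes of its six sides. Direct calculation gives von Staudt's relations:
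$$
\begin{aligned}
s_{13}+s_{24}&=s_{14}+s_{23}&&\text{if }s_{12}=s_{34}=\infty,\\
s_{13}\,s_{24}&=s_{14}\,s_{23}&&\text{if }s_{12}=0,\ s_{34}=\infty.
\end{aligned}
$$
Conversely, suppose that six slopes satisfy one of these relations, and that slopes assigned to adjacent sides are distinct. Then they are realized by such a quadrangle, which is unique up to translation and dilation.

For each step add a general such quadrangle, with its four vertices and six sides. Take $s_{13}$ and $s_{24}$ to be the operands, $s_{14}$ to be 0 for a sum or 1 for a product, and $s_{23}$ to be the result. In the last step use $v'$ as the result.

The list $I$ says that the marked points lie on $L$, and that each side contains its two vertices and its marked point. Thus $|I|=m+\gamma+2+18\gamma$. The quadrangles can be translated independently, so there are no other incidences or coincidences.

A nearby realization is given by the following data:

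- the line $L$ and its points $\infty,0,1$, which depend on 5 parameters;
- a solution of $v=v'$ in $\mathbf A^m_S$;
- three parameters for each quadrangle.

Let $Y$ be the component over $f=0$. Its function field is purely transcendental over $K$, and its dimension is $m+3\gamma+5$. The ambient space has dimension $2(11\gamma+m+3)+1$. The difference is $|I|$. ∎

Write the generic member of $Y$ in coordinates $X_0,X_1,X_2$. Since $Y$ is invariant under projective transformations, the coordinate triangle is general with respect to it. In particular its points $q$ and its lines $l$ have nonzero coordinates.

In a second plane, with coordinates $x_0,x_1,x_2$, consider the curves
$$T_i:\ x_i=0,\qquad T_q:\ \sum x_i/q_i=0,\qquad C_l:\ \sum l_i^2x_i^2-2\sum_{i<j}l_il_jx_ix_j=0.$$
Let $H_0$ be their union. Its degree is
$$e_0=3+(5\gamma+m+2)+2(6\gamma+1)=17\gamma+m+7.$$
The dual of $C_l$ is
$$l_0\xi_1\xi_2+l_1\xi_0\xi_2+l_2\xi_0\xi_1=0.\tag{6}$$
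So the smooth conics tangent to $T_0,T_1,T_2$ are exactly the $C_l$ with $l_0l_1l_2\ne0$. Moreover, $T_q$ is tangent to $C_l$ if and only if $q\in l$.

**Lemma G.** *The conics of $H_0$ meet one another transversely, and no point lies on three components of $H_0$.*

*Proof.* The conics (6) for $l$ and $l'$ meet at the three coordinate points, and at the point whose coordinates are the reciprocals of those of $l\cap l'$. These four points are distinct. So the two conics are transverse, and hence so are $C_l$ and $C_{l'}$.

To a point $x$ of the second plane attach the conic
$$K_x:\ x_0X_1X_2+x_1X_0X_2+x_2X_0X_1=0$$
in the first plane. It passes through the three coordinate points.

Suppose that all $x_i\ne0$, so that $K_x$ is smooth. Then $x\in T_q$ if and only if $K_x$ contains $q$, and $x\in C_l$ if and only if $K_x$ is tangent to $l$. The smooth conics satisfying three distinct conditions of these kinds form a set of dimension at most 2. This is clear for three points, or for two points and a line, and the other cases are dual. Three general points lie on no such conic. So $x$ is on at most two components.

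Suppose that $x_0=0$ and $x_1x_2\ne0$. Let $\ell$ be the line $x_1X_2+x_2X_1=0$, which passes through $(1:0:0)$. Then $x\in T_q$ if and only if $\ell$ contains $q$, and $x\in C_l$ if and only if $\ell$ contains $l\cap\{X_0=0\}$. All these points are distinct, and the general point $(1:0:0)$ is not collinear with two of them. So $x$ lies on at most one component besides $T_0$.

The other sides are treated in the same way. A coordinate point lies on no $T_q$ or $C_l$. ∎

Number the components of $H_0$ as $H_1,H_2,\dots$, beginning with the three coordinate lines. Let $e_i\in\{1,2\}$ be their degrees. Note that $i<e_0$.

**Lemma H.** *Let $\Sigma$ be a finite subscheme of $H_0$ that is reduced at the singular points of $H_0$ and has length at most $e_iw$ on each $H_i$. Then $\Sigma$ imposes independent conditions on curves of degree $w+e_0+2$. The general such curve through $\Sigma$ is smooth. It meets each $H_i$ with the least possible multiplicity at each point of $\Sigma$, and elsewhere it is transverse to any given reduced curve.*

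*Proof.* Let $\Sigma'$ be the part of $\Sigma$ outside $H_1$. There is an exact sequence
$$0\to\mathcal I_{\Sigma'}(j-e_1)\to\mathcal I_\Sigma(j)\to\mathcal O_{H_1}(j)(-\Sigma\cap H_1)\to0.$$
The last term has no $H^1$ when $j\ge w$. Removing the components one at a time gives $H^1(\mathcal I_\Sigma(j))=0$ for $j\ge w+e_0$.

By Castelnuovo–Mumford regularity, $\mathcal I_\Sigma(w+e_0+1)$ is globally generated. This gives the assertions at the points of $\Sigma$. It also shows that the curves of degree $w+e_0+2$ through $\Sigma$ embed the complement of $\Sigma$. So Bertini's theorem applies there, in any characteristic. ∎

*Proof of Theorem 2.* Let $j\le e$ be the largest integer with $\binom e2-\binom{e-j}2\le\delta$, and put $w=e-j-2e_0-2$. Then $w\ge2e_0$, and
$$0\le\delta-\binom e2+\binom{e-j}2\le w+2e_0\le3w-12.$$
Write this remainder as $\delta_1+\delta_2+\delta_3$ with $0\le\delta_i\le w-i-2$, and put $\delta_i=0$ for $i>3$. Define
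$$o_i=e_iw-i-\delta_i\ \ge2.$$

We now make the following choices, each in a general way.

1. Choose the three lines $T_i$. Normalizing one coefficient of each equation fixes the coordinates $x_i$. Choose a member of $Y$, and so obtain $H_0$.
2. Choose a point on each $H_i$. By Lemma H, choose a smooth curve $H'$ of degree $w+e_0+2$ that has contact of order $o_i$ with $H_i$ at that point and is otherwise transverse to $H_0$.
3. Choose $j$ further lines. Let $H$, of degree $e$, be their union with $H_0$ and $H'$.
4. Declare free all nodes on the $j$ lines, and $\delta_i$ of the transverse intersections of $H'$ with $H_i$. This makes $\delta$ free nodes. Let $\Sigma$ be the set of remaining singular points of $H$.
5. Choose a curve $G$ of degree $k$ through $\Sigma$.

The number of points of $\Sigma$ on $H_i$ is at most
$$e_i(e_0-e_i)+e_i(e_0+2)+i+1\le e_i(3e_0+1).$$
So Lemma H applies in step 5, and $(G,H)$ is admissible. For $P\in\Sigma$, let $o_P$ be the order of contact of the two branches of $H$ at $P$. Then $n=2\sum o_P\le2e_0e$.

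The data 1–5 form a family that maps generically finitely to $B$. Step 4 is a finite choice, and we take one irreducible component of the family. Let $Z$ be the closure of its image.

We compute the codimension of $Z$. Splitting $H$ into components of the given degrees costs the sum of the pairwise products of those degrees. By Bézout's theorem this is $\sum o_P+\delta$. The contacts cost $\sum(o_P-1)$: for $H_0$ this follows from (6) and Lemma F, and for $H'$ from Lemma H. Passing $G$ through $\Sigma$ costs $|\Sigma|$. The total is $2\sum o_P+\delta=n+\delta$.

Next we show that $Z$ is a component. Suppose that a point of $B_{n,\delta}$ specializes to the generic point of $Z$. Realize the specialization by a pair $(\tilde G,\tilde H)$ over a complete discrete valuation ring $R$ with algebraically closed residue field.

By Lemma A, near each singular point of $H$ the surface $\tilde H$ is formally a union of two branches smooth over $R$, with constant order of contact. So the normalization of $\tilde H$ is smooth over $R$, and its special fiber is the disjoint union of the components of $H$. Since $R$ is complete, each component lifts separately.

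The lifted conics are tangent to the lifted $T_i$. By (6), the lift of $H_0$ therefore comes from a realization of $I$ over $R$. This realization specializes to the generic point of the component $Y$, so it lies in $Y$. By Lemma A again, the lift of $H'$ has the contacts of step 2, and $\tilde G$ contains the lift of $\Sigma$. These are independent linear conditions, so $(\tilde G,\tilde H)$ lies in $Z$. Thus $Z$ is a component.

For (i), each line of $H$ contains at least $k-(3e_0+1)$ transverse intersections with $G$. Conics have no flexes. The linear system of $H'$ contains the union of $H_0$ with any curve of degree $w+2$. So some member, and hence the general member, has a smooth point that is not a flex.

Assertion (ii) follows from Lemma F and the formula for $e_0$.

For (iii), suppose that $\delta=0$. Then steps 3 and 4 involve no choice. Each $H_i$ is a rational curve over the field of the preceding choices, since each conic has a rational point of tangency with $T_0$. So the field of our data is purely transcendental over $K$. Components of $H_0$ of equal degree have distinct orders $o_i$, so the pair $(G,H)$ determines all the labels and all the data. In characteristic zero the map to $Z$ is therefore birational. ∎

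## 4. Bad primes

**Theorem 3.** *Let $p$ be an odd prime. If $400\,d\log_2p\le b\le N(d)-\delta$, then*
$$\chi_p(d,\delta,b)<\chi_0(d,\delta,b).$$
*In particular, if $3\le p\le2^{d/800}$, then fewer smooth curves of degree $d$ are tangent to $N(d)$ general lines in characteristic $p$ than in characteristic zero, even when they are counted with multiplicity.*

*Proof.* Take $e_0$ and $k$ from Theorem 2 with $f=p$, and put $e=d-2k$. Then
$$2k+2e_0=10e_0+6\le340\log_2p+76\le400\log_2p.$$
So $b\ge(2k+2e_0)d$. Since $b\le N(d)$, we get $d\ge20e_0+9$, and hence $e\ge4e_0+2$. Also $N(d)-\binom e2\le(2k+2)d$, so
$$\delta\le N(d)-b\le\binom e2-(2e_0-2)d\le\binom e2-\binom{4e_0+2}2.$$
Theorems 2 and 1 now give a degeneration $\mathcal D=\mathcal D_Z$ over $p$, of dimension $s=N(d)-\delta$. By (1), it suffices to show that $\int_{\mathcal D}\mu^{s-b}\nu^b>0$.

We claim that the second projection $(g^2h,\check F_D)\mapsto\check F_D$ is generically finite on $\mathcal D$. We recover the data from the components of (3), up to finitely many choices.

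- A general $D$ consists of more than $k^2$ distinct points. They give linear components of $\check F_D$, and they determine $G$.
- Each transverse intersection of $G$ and $H$ also gives a linear component. By Theorem 2(i), these points determine the lines of $H$.
- Any other component of $H$ has $y''\ne0$ at a general point, in suitable affine coordinates. Its tangent lines $Y=y'X+(y-xy')$ satisfy $d(y-xy')/dy'=-x$. So it is the dual of its dual, and its dual is a nonlinear component of $\check F_D$.

Formula (3) then determines $D$. This proves the claim.

The general fiber of the first projection has dimension
$$\dim|\mathcal L|\le kd+ke+n\le(2k+2e_0)d\le b.$$
So the image of that projection has dimension at least $s-b$. Cut $\mathcal D$ by $s-b$ general hyperplanes of the first factor. The result is nonempty, has pure dimension $b$, and meets the open set on which the second projection is quasi-finite. Hence $\nu^b$ is positive on it. ∎

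## 5. Murphy's law for degenerations

In this section $\delta=0$, so $\Gamma_{\mathbf C}$ compactifies the space of smooth curves of degree $d$.

**Theorem 4.** *Let $X$ be an irreducible variety over $\overline{\mathbf Q}$. For every sufficiently large $d$, some degeneration of $\Gamma_{\mathbf C}$ is birational to the product of $X_{\mathbf C}$ with a projective space.*

*Proof.* Let $K$ be the function field of a model of $X$ over a number field. Choose a transcendence basis $t_1,\dots,t_{m-1}$ of $K$ over $\mathbf Q$ and a primitive element $t_m$. After adding an integer to $t_m$, we may assume that $0,1,t_1,\dots,t_m$ are distinct. Let $f$ be the irreducible relation among the $t_i$.

For all large $d$, Theorem 2 gives a component $Z$ whose function field is purely transcendental over $K$. In characteristic zero the divisor $E$ is defined over that field. So the degeneration $\mathcal D_Z$ of Theorem 1 is birational to a projective bundle over $Z$. One of its geometric components is the required degeneration. ∎

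Taking $K$ to be a number field, we see that the absolute Galois group of $\mathbf Q$ acts faithfully on the set of degenerations of all degrees. Thus no list of multiplicities, genera, and singularity types can distinguish them all.

A *variety of complete curves* is a smooth projective variety $W$ with a birational morphism to $\Gamma_{\mathbf C}$. The complete conics and Aluffi's complete cubics [1] are examples.

**Corollary.** *Let $X$ be a smooth projective variety over $\overline{\mathbf Q}$. For all sufficiently large $d$, every variety $W$ of complete curves of degree $d$ satisfies*
$$h^{1,j+1}(W)\ge h^{0,j}(X)\qquad(j\ge1).$$
*In particular, for large $d$, every such $W$ has nonzero odd cohomology and admits no cell decomposition.*

*Proof.* Put $N=N(d)$. The map $W\to\mathbf P^N$ is an isomorphism over the complement of a set of dimension at most $N-2$. Let $W_i$ be smooth projective models of its exceptional prime divisors.

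The coefficient of $u^{N-1}v^{N-1-j}$ in the Hodge–Deligne polynomial is additive. It vanishes for $\mathbf P^N$ and for varieties of dimension at most $N-2$. Hence
$$h^{N-1,N-1-j}(W)=\sum_ih^{N-1,N-1-j}(W_i).$$
By Serre duality, $h^{1,j+1}(W)=\sum_i h^{0,j}(W_i)$. One of the $W_i$ dominates the degeneration of Theorem 4, and hence dominates $X$. This gives the inequality. For the last assertion, take $X$ to be an elliptic curve. ∎

## 6. An example, a variation, and further remarks

### (a) Quartics

Take $d=4$ and $\delta=0$. If $G$ is a line and $H$ is a conic, there are three families of admissible pairs. The conic may be transverse to $G$, or tangent to $G$, or a pair of lines meeting on $G$. Here $n=0,1,2$, and each family has the expected codimension.

The families have dimensions $7,6,5$ over $\mathbf C$, and Theorem 1 supplies $6,7,8$ free branch points on $G$. We obtain three degenerations of dimension 13. They are the divisors called $P$, $Q$, and $Y$ in [13]. The case $k=2$, $e=0$ gives the divisor of double conics with eight branch points.

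### (b) Contacts with other curves

By [5], ordinary contact with a curve of degree $d_j$ and class $\check d_j$ is represented by the factor $d_j\nu+\check d_j\mu$; see also [3, §6(d)]. A product of $N(d)$ such factors has nonnegative coefficients, and the coefficient of $\nu^{N(d)}$ is positive.

By (1) and Theorem 3, its value on the family of smooth curves of degree $d$ therefore drops at every odd prime $p\le2^{d/800}$. This applies in particular to the number of smooth curves tangent to $N(d)$ general conics, which for $d=2$ is Chasles's 3264.

### (c) Deformations in characteristic zero

The same mechanism works when the prime $p$ is replaced by a point in the moduli space of a surface.

**Theorem 5.** *Let $Q_0,\dots,Q_4$ be points of the complex plane $\mathbf P^2$ with algebraic coordinates, no three collinear. Count the reduced curves of degree $d$ that have a fivefold point at $Q_0$, pass through $Q_1,\dots,Q_4$, and are tangent to $N(d)-19$ general lines. For all sufficiently large $d$, this number is strictly smaller than it is for five general points.*

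*Proof.* Let $\alpha\ne0,1,\infty$ be the cross-ratio of the four lines $Q_0Q_i$. Replace $S$ by an open subset of a general line over $\overline{\mathbf Q}$ through $Q_4$, along which $Q_4$ moves. The cross-ratio takes the value $\alpha$ at only one point of $S$.

Impose the assigned points on the curves $F$ and $H$. This lowers the dimensions of $\mathbf P^{N(d)}_S$ and of $B$ by 19 each. Let $\Gamma$ be the closure of the graph of $F\mapsto\Delta_F$, and take $\delta=0$. In an admissible pair we now require that $G$ avoid the $Q_i$, and that the only singular point of $H$ outside $G$ be an ordinary fivefold point at $Q_0$.

Then (1), (4), and Lemmas A–D are unchanged. In Lemma E the factor $\tilde h$ inherits the assigned points from $F$, because $\tilde g$ is a unit there. So Theorem 1 holds as well. The check that $F$ belongs to $V$ is no longer needed, since $\Delta_F\ne0$ suffices.

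It remains to construct a component $Z$ of the expected codimension over the special point of $S$. Apply Lemma F to the minimal polynomial of $\alpha$, and take the geometric component $t_1=\alpha$. Add a general point $q_0$, the four lines joining it to the points $\infty,0,1,\alpha$ of $L$, and a general point $q_i$ on each of these lines. The codimension is still the number of incidences. The conic $C$ through $q_0,\dots,q_4$ is general with respect to the original configuration, and $q_1,\dots,q_4$ have cross-ratio $\alpha$ on it.

Now take the three coordinate points to be general points *of $C$*. Then $C=K_x$ for some point $x$. The proof of Lemma G applies at every other point, because a line, or a smooth conic other than $C$, meets $C$ in a finite set.

At $x$ exactly the five lines $T_{q_i}$ meet. The map $q\mapsto T_q$ identifies $C$ with the pencil of lines through $x$, so $T_{q_1},\dots,T_{q_4}$ have cross-ratio $\alpha$. Move $H_0$ by a general projective transformation that carries these four lines to the lines $Q_0Q_i$. Choose $H'$ and $G$ as in the proof of Theorem 2, omitting $Q_0$ from $\Sigma$. This defines $Z$.

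With a general coordinate triangle the five lines would meet in ten nodes, and the family of pairs would have dimension $N(k)+N(e)-(n+20)$. Placing the triangle on $C$ costs 3, and fixing the pencil of lines costs 5. The curve $G$ is freed from 10 conditions. Thus
$$\dim Z=N(k)+N(e)-n-18=\dim B-n.$$

Consider any lift within $B_{n,0}$ over a discrete valuation ring. The fivefold point splits into five smooth branches, so the components and the configuration lift as before. On the lifted configuration $t_1$ is still $\alpha$. The five lifted lines pass through $Q_0$, and four of them pass through $Q_1,\dots,Q_4$. So the lifted points still have cross-ratio $\alpha$, and the lift lies in $Z$. Hence $Z$ is a component.

As in §4, the second projection is generically finite on $\mathcal D_Z$. By (1), the number at the special point of $S$ is smaller than the number at its generic point. The latter is at most the number for five general points. ∎

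Blowing up the five points gives a del Pezzo surface of degree 4, and every such surface over $\overline{\mathbf Q}$ arises in this way. All these surfaces are deformation equivalent, so they have the same Gromov–Witten invariants. Thus the Gromov–Witten invariants of a del Pezzo surface do not determine its characteristic numbers.

### (d) The size of the bad primes

For each $d$ only finitely many primes are bad, because each $\mathcal D$ in (1) is a component of the boundary of $\Gamma$. Theorem 3 shows that any bound for these primes must grow at least exponentially with $d$. We have not tried to optimize the constant 400, and we do not know the least degree that has a bad prime $p>d$. Our method proves that solutions are lost, but it does not compute how many.
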